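\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\alph*),itemsep=0pt}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{arabictheorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\w}{\rightharpoonup}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\Op}{Op}
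\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}

\title{\textbf{Stiff constraints in nonlinear wave equations and\\ the wave map--Vlasov limit in one dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1991, Keller and Rubinstein found formally that a vector wave equation in a stiff constraining potential converges to a wave map equation forced by fast normal oscillations. Shatah--Zeng justified this limit for smooth data, locally in time. We determine the limit in one space dimension for large data of finite energy and for all time, in particular beyond caustics. It is a wave map coupled to a relativistic Vlasov equation for the action of the normal oscillations. Besides an energy bound, we assume only that the data have no tangential oscillations at the resonant wavelength, and we show that this assumption cannot be dropped. For bounded, compactly supported Vlasov data and regular wave map data, the limit is unique.
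\end{abstract}

\tableofcontents

\section{Introduction}

In Classical Mechanics, a holonomic constraint is an idealization of a very stiff restoring force. Let $V\geq0$ be a potential on $\R^n$ which vanishes on a hypersurface $N$, and let $m(p)$ be the frequency of small oscillations normal to $N$ at $p$. Rubin--Ungar \cite{RU} showed that solutions of $\ddot U+\e^{-2}\nabla V(U)=0$ with bounded energy need not converge to geodesics of $N$. The normal oscillation conserves its \emph{action} $I$, and the limit moves in the potential $Im$. See \cite{Takens,Bornemann} for the finite-dimensional theory and \cite{DG} for a recent discussion in continuum mechanics.

Here we study the same question for waves, that is, for
\begin{equation}\label{eq:main}
\p_t^2U_\e-\Delta U_\e+\e^{-2}\nabla V(U_\e)=0 .
\end{equation}
This is the penalty approximation of wave maps into $N$. In the presence of enough symmetry, conservation laws show that the limits are wave maps, see Shatah \cite{Shatah88} for spheres and Freire \cite{Freire} for homogeneous spaces. For general potentials, Keller--Rubinstein \cite{KR} carried out a formal expansion in which the normal oscillation has a single phase $S/\e$. The phase solves the eikonal equation $S_t^2-|\nabla S|^2=m(u)^2$, the amplitude is transported along the rays, and the oscillation exerts a force on the limit map $u$. Shatah--Zeng \cite{SZ} proved well-posedness of the resulting system, by the Nash--Moser theorem, and justified the limit for smooth data, locally in time.

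This description requires a smooth phase. It stops when the rays cross, and it does not apply to general data of finite energy. The following problem therefore remains.

\begin{problem}\label{prob}
Find and justify a closed system describing the limit of solutions of \eqref{eq:main} with bounded energy, on arbitrary time intervals.
\end{problem}

We solve Problem \ref{prob} in one space dimension, for potentials with a single normal frequency. This includes all nondegenerate constraints to closed hypersurfaces.

\begin{maintheorem}
Consider solutions of \eqref{eq:main} on $\R\times\T$ with bounded energy, whose data have no tangential oscillations at wavelength $\e$. Along a subsequence they converge, for all time, to a wave map coupled to a relativistic Vlasov gas of particles of mass $m(u)$.
\end{maintheorem}

The precise statement is Theorem \ref{thm:limit}. No smallness, smoothness or ansatz is assumed, and without the condition on the tangential data the conclusion is false, see Appendix \ref{app}. We do not address higher dimensions. The argument has three parts.
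\begin{enumerate}[label=\arabic*.]
\item \textbf{The limit system:} the normal displacement solves a semiclassical Klein--Gordon equation whose mass depends on the solution. Energy fluxes through null lines give enough control to state a kinetic equation for it.
\item \textbf{The cubic terms:} the nonlinearities enter the kinetic equation through cubic expressions which are not small, and not all controlled by the energy. We remove them by compensated compactness. One of them is resonant, and we show that it is never excited.
\item \textbf{The force term:} the gas may contain point masses, across which the force jumps. We prove that a point mass feels the mean of the two values.
\end{enumerate}
We now describe these parts in turn.

\subsection{The limit system}

Let $\T=\R/\mathbb Z$. Throughout, $V\in C^\infty(\R^n;[0,\infty))$ satisfies $\liminf_{|U|\to\infty}V(U)>0$, its zero set $N$ is a closed submanifold, and
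\begin{equation}\label{eq:V}
D^2V(p)=M(p)\,\Pi_p^\perp\quad(p\in N),\qquad M=m^2>0 .
\end{equation}
Here $\Pi_p$ and $\Pi_p^\perp$ are the projections onto $T_pN$ and its orthogonal complement. For hypersurfaces, \eqref{eq:V} is just nondegeneracy. We write $\nabla M$ for the gradient on $N$, $\pi$ for the nearest point projection onto $N$, and
\[
A(p)(X,Y)=D^2\pi(p)(\Pi_pX,\Pi_pY),\qquad B(p)(X,Y)=D^2\pi(p)(\Pi_pX,\Pi_p^\perp Y).
\]
The second fundamental form $A$ takes normal values, while $B$ takes tangent values. We use null coordinates
\[
\alpha=\tfrac12(t+x),\quad \beta=\tfrac12(t-x),\qquad \p_+=\p_\alpha=\p_t+\p_x,\quad \p_-=\p_\beta=\p_t-\p_x .
\]
Solutions with bounded energy stay within $O(\e^{1/2})$ of $N$, see Section \ref{sec:apriori}. Hence we can write
\[
U_\e=v_\e+\e w_\e,\qquad v_\e=\pi(U_\e).
\]
Suppose that $v_\e(t)\to u(t)$ uniformly, and set $h(t,x,\xi)=\sqrt{\xi^2+M(u(t,x))}$ and $\Op(a)=a(x,\e D_x)$. The \emph{action measure} at time $t$ is the measure $f_t\geq0$ on $\T\times\R$ such that, for all real $a\in C_c^\infty(\T\times\R)$,
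\begin{equation}\label{eq:action}
\int a^2\dd f_t=\lim_{\e\to0}\tfrac12\big\|\Op(ah^{1/2})w_\e(t)+i\Op(ah^{-1/2})\,\e\p_tw_\e(t)\big\|_{L^2(\T)}^2 .
\end{equation}

\begin{hypotheses}\label{hyp}
Let $U_\e$, for a sequence $\e\to0$, be solutions of \eqref{eq:main} on $\R\times\T$ such that:
\begin{enumerate}
\item the conserved energies $\int_\T\big(\frac12|\p_tU_\e|^2+\frac12|\p_xU_\e|^2+\e^{-2}V(U_\e)\big)\dd x$ are bounded;
\item $v_\e(0)\to u_0$ uniformly, $\p_tv_\e(0)\w u_1$ in $L^2$, and the action measure $f_0$ exists;
\item $\psi(\e D_x)\p_\pm v_\e(0)\to0$ in $L^2(\T)$ for every $\psi\in C_c^\infty(\R\setminus\{0\})$.
\end{enumerate}
\end{hypotheses}

Given (a), condition (b) holds along a subsequence. Condition (c) holds, for instance, if the tangential parts of $\p_tU_\e(0)$ and $\p_xU_\e(0)$ converge strongly in $L^2$. The normal parts may oscillate and concentrate arbitrarily.

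The \emph{wave map--Vlasov system} is
\begin{gather}
\p_t^2u-\p_x^2u=A(u)(\p_+u,\p_-u)-\tfrac12\nabla M(u)\,\rho,\qquad \rho=\dd t\int_{\xi\in\R}\frac{\dd f_t}{h},\label{eq:WM}\\
\p_tf+\p_x\Big(\frac{\xi}{h}f\Big)-\p_\xi\Big(\frac{F}{2h}f\Big)=0,\qquad F=\tfrac12\nabla M(u)\cdot\big[(\p_+u)^*-(\p_-u)^*\big].\label{eq:Vlasov}
\end{gather}
Here $(\p_\pm u)^*$ is the mean of the two one-sided limits of $\p_\pm u$ in the direction $\p_\mp$. If $u$ is $C^1$ then $F=\p_xM(u)$, and \eqref{eq:Vlasov} is the Liouville equation of $h$.

\begin{definition}\label{def}
A \emph{weak solution} on a time interval consists of a continuous map $u$ into $N$ and measures $f_t\geq0$ such that:
\begin{enumerate}
\item $\p_\pm u(t)$ is bounded and weakly continuous in $L^2(\T)$, $f_t$ is weakly continuous, and $\int h\dd f_t$ is bounded;
\item on bounded sets, $\p_+u\in L^2_\alpha L^\infty_\beta$, $\p_-u\in L^2_\beta L^\infty_\alpha$, and the projections of $\rho$ to the $\alpha$ and $\beta$ axes have bounded densities;
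\item \eqref{eq:WM} and \eqref{eq:Vlasov} hold in the sense of distributions.
\end{enumerate}
\end{definition}

Since $\dd t\dd x=2\dd\alpha\dd\beta$, we write the disintegration provided by (b) as $\rho=2\rho_\alpha\dd\alpha$. By \eqref{eq:WM}, for almost every $\alpha$,
\begin{equation}\label{eq:line}
\p_\beta(\p_+u)=A(u)(\p_+u,\p_-u)-\tfrac12\nabla M(u)\rho_\alpha .
\end{equation}
Thus $\p_+u(\alpha,\cdot)$ has locally bounded variation, and $(\p_+u)^*$ is defined $\rho$-almost everywhere. It is locally $\rho$-integrable by (b). The same is true of $(\p_-u)^*$, so \eqref{eq:Vlasov} is meaningful. Testing it with cutoffs in $\xi$ shows that the total action $f_t(\T\times\R)$ is conserved.

\begin{arabictheorem}\label{thm:limit}
Assume Hypotheses \ref{hyp}(a,b). Along a subsequence, the following hold.
\begin{enumerate}
\item {\normalfont\textbf{Limit equation.}} $U_\e\to u$ locally uniformly on $\R\times\T$, and $|w_\e|^2\w\rho$ as measures. The pair $(u,\rho)$ satisfies the first equation in \eqref{eq:WM}, and $(u,\p_tu)(0)=(u_0,u_1)$.
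\item {\normalfont\textbf{Vlasov equation.}} If Hypothesis \ref{hyp}(c) also holds, then the action measure $f_t$ exists for every $t\in\R$, $\rho$ is given by the formula in \eqref{eq:WM}, and $(u,f)$ is a weak solution on $\R$.
\end{enumerate}
\end{arabictheorem}

For regular data the system determines the limit, so that no subsequence is needed.

\begin{arabictheorem}\label{thm:unique}
Consider weak solutions on $[0,T]$ with given data $u_0\in W^{2,\infty}$, $u_1\in W^{1,\infty}$ and $f_0$ of compact support.
\begin{enumerate}
\item {\normalfont\textbf{Weak--strong uniqueness.}} If one of them has $\rho\in L^\infty$, then it is the only one.
\item {\normalfont\textbf{Regularity.}} If $f_0\in L^\infty$, then each of them has $f$, $\rho$ and $\p_x\p_\pm u$ in $L^\infty$. In particular, there is at most one.
\end{enumerate}
\end{arabictheorem}

\begin{remark}[Single phase data]
Take the $\e$-independent data $U_\e(0)=u_0\in H^1(\T;N)$ and $\p_tU_\e(0)=u_1+\nu\in L^2$, with $u_1$ tangent and $\nu$ normal. Then Hypotheses \ref{hyp} hold with $f_0=\frac{|\nu|^2}{2m(u_0)}\dd x\otimes\delta_{\xi=0}$. A smooth solution of the wave equation in \eqref{eq:WM} coupled to
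\[
S_t=-\sqrt{S_x^2+M(u)},\qquad \p_t(\rho S_t)=\p_x(\rho S_x)
\]
gives the weak solution $f=h\rho\,\delta_{\xi=S_x}$. Theorems \ref{thm:limit} and \ref{thm:unique}(a) therefore justify the single phase description during its whole smooth lifespan, and continue it for all later times. For data independent of $x$ we recover the theorem of Rubin--Ungar.
\end{remark}

\subsection{The cubic terms}

The normal displacement satisfies $\e^2\p_+\p_-w_\e+M(v_\e)w_\e=\e G_\e$, where $G_\e$ is quadratic to leading order. A source of this size contributes at order one to the transport of action. It produces terms of the types
\[
w\,w\,w,\qquad \p_\pm v\;w\,w,\qquad \p_+v\;\p_-v\;w ,
\]
and the second type also arises from the oscillations of the coefficient $M(v_\e)$. The use of trilinear compensated compactness to remove such terms from the transport equation of a defect measure is a technique of Huneau--Luk \cite{HL} and Guerra--Teixeira da Costa \cite{GT}, see also \cite{JMR}. As in \cite{HL,GT}, in Lemma \ref{lem:gww} we exchange a derivative of the coefficient for the difference of the wave operators on the other two factors.

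Those papers treat massless waves under assumed higher integrability, whereas here only the energy is bounded. For the first type we combine the absence of quadratic Klein--Gordon resonances, familiar from Shatah's normal forms \cite{Shatah85}, with a Strichartz estimate on intervals of length $\e^{2/3}$. The third type is resonant: two colliding tangential waves of wavelength $\e$ can create a normal wave. We prove in Proposition \ref{prop:nonres} that such tangential waves cannot appear unless they are present initially.

\subsection{The force term}

It remains to identify the limit of the product of $\p M(v_\e)$ with the phase space density of $w_\e$. Both factors converge only weakly, and the first jumps where the second concentrates. This is the usual obstruction in nonlinear semiclassical limits of a single wave function, see \cite{LP,CFMS}. For the one-dimensional Schr\"odinger--Poisson system it was overcome by Zhang--Zheng--Mauser \cite{ZZM}, who obtained measure solutions in the sense of Zheng--Majda \cite{ZM}, with the force defined by Vol'pert's symmetric average. Our definition of $F$ follows theirs.

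We argue on null lines. An interaction functional of the kind used by Bony \cite{Bony} shows that, on almost every null line, each point mass has a single momentum. The mutual forces between parts of a concentrating wave packet then cancel by antisymmetry, which leaves the symmetric average.

\section{Preliminaries on norms and semiclassical measures}

\subsection{Norms and multipliers}

We lift functions on $\R\times\T$ to $\R^2$ and write $y=(t,x)$. Let $e_\pm=(1,\pm1)$, so that $\p_\pm$ is the derivative along $e_\pm$. With suprema over all unit squares $Q$ in the coordinates $(\alpha,\beta)$, put
\[
\|g\|_p=\sup_Q\|g\|_{L^p(Q)},\qquad \|g\|_{X_+}=\sup_Q\|g\|_{L^2_\alpha L^\infty_\beta(Q)},\qquad \|g\|_{Y_+}=\sup_Q\|g\|_{L^\infty_\alpha L^2_\beta(Q)} .
\]
Define $X_-$ and $Y_-$ by exchanging $\alpha$ and $\beta$. These norms are translation invariant, and
\begin{equation}\label{eq:XY}
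\|gg'\|_2\leq\|g\|_{X_\pm}\|g'\|_{Y_\pm},\qquad \|g\|_{Y_\pm}\leq\|g\|_{X_\mp}.
\end{equation}
For $z=z^+e_++z^-e_-$ let $S_zg(y)=g(y+\e z)$. Frequencies are written $\sigma=(\tau,\xi)$, and $\sigma_\pm=\tau\pm\xi$, so that $\sigma\cdot z=\sigma_+z^++\sigma_-z^-$. For $\chi\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:mult}
\chi(\e D)=\int K(z)S_z\dd z,\qquad\text{where }\chi(\sigma)=\int K(z)e^{i\sigma\cdot z}\dd z .
\end{equation}
This operator is bounded in all of the above norms, uniformly in $\e$.

The symbol $\w$ denotes convergence in distributions. If a sequence is locally bounded in $L^1$, we may multiply it by a locally uniformly convergent sequence of continuous functions and pass to the limit. Applying $S_z$ to the whole sequence does not change its limit. We use these two facts, and dominated convergence in integrals such as \eqref{eq:mult}, without comment.

\subsection{Semiclassical measures}

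The facts in this subsection are standard, see \cite{GMMP,LP}. We use symbols $a(x,\xi)$ which are compactly supported and smooth in $\xi$, with all $\xi$-derivatives continuous in $(x,\xi)$. The operators $\Op(a)$ are uniformly bounded on $L^2(\T)$, and
\[
\Op(a)\Op(b)-\Op(ab)\to0,\qquad \Op(a)^*-\Op(\bar a)\to0
\]
in operator norm. Continuity in $x$ suffices here, by the kernel representation and dominated convergence.

If $g_\e$ is bounded in $L^2(\T;\mathbb C^d)$ then, along a subsequence, there is a finite non-negative Hermitian matrix of measures $\nu^{ij}$ with $\langle\Op(a)g_\e^i,g_\e^j\rangle\to\int a\dd\nu^{ij}$ for all such $a$. Apply this to $(w_\e,\e\p_tw_\e)(t)$. If $w_\e(t)$ and $\e\p_{t,x}w_\e(t)$ are bounded in $L^2$, we see that \eqref{eq:action} defines a measure along a subsequence, and that $\int h\dd f_t\lesssim1$.

In spacetime, if $w_\e$ is $\R^n$-valued and $\|w_\e\|_2+\|\e\p w_\e\|_2\lesssim1$, then along a subsequence there is a measure $\mu(\dd y,\dd\sigma)\geq0$, even in $\sigma$, such that
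\begin{equation}\label{eq:mu}
S_zw_\e\cdot w_\e\w\int_\sigma e^{i\sigma\cdot z}\dd\mu\quad\text{for all }z,\qquad \chi_1(\e D)w_\e\cdot\overline{\chi_2(\e D)w_\e}\w\int_\sigma\chi_1\bar\chi_2\dd\mu .
\end{equation}
Here $\int_\sigma$ denotes integration in $\sigma$ only, so the result is a measure in $y$.

\subsection{Two classical results}

The first is the Strichartz estimate for the Klein--Gordon equation \cite{Strichartz}, rescaled and combined with Duhamel's formula.

\begin{theorem}\label{thm:Str}
Let $M_0$ range in a compact subset of $(0,\infty)$. If $\e^2\p_+\p_-g+M_0g=r$ on $I\times\R$ and $t_0\in I$, then
\[
\e^{1/6}\|g\|_{L^6(I\times\R)}\lesssim\|(g,\e\p_tg,\e\p_xg)(t_0)\|_{L^2(\R)}+\e^{-1}\|r\|_{L^1(I;L^2(\R))}.
\]
\end{theorem}

The second is the superposition principle \cite[Theorem 8.2.1]{AGS}. It applies on $\T\times\R$, which we may embed in $\R^3$.

\begin{theorem}\label{thm:super}
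Let $(f_t)_{t\in[0,T]}$ be a weakly continuous family of finite non-negative measures solving a continuity equation with a bounded Borel vector field. There is a measure $\eta$ on the integral curves of this field whose marginal at each time $t$ is $f_t$.
\end{theorem}

\section{The wave equation with a stiff potential}\label{sec:apriori}

In this section and the next two we assume Hypotheses \ref{hyp}(a,b), and we usually omit the index $\e$. For fixed $\e$, \eqref{eq:main} is globally well-posed in $H^1\times L^2$ and preserves smoothness. Approximating $U_\e$ in this space to within $\e^2$ on $|t|\leq1/\e$, we may assume that it is smooth.

\subsection{The tangential and normal equations}

Let $d=\min(\operatorname{dist}(U,N),1)$. Then $d^2\lesssim V(U)$, so at each time
\[
\|d\|_{L^\infty}^2\leq\|d\|_{L^2}^2+2\|d\|_{L^2}\|\p_xd\|_{L^2}\lesssim\e .
\]
Thus $v$ and $w$ are defined for small $\e$, and
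\begin{equation}\label{eq:basic}
|\p v|+|\e\p w|\lesssim|\p U|,\qquad \sup_t\|w(t)\|_{L^2(\T)}\lesssim1,\qquad \|w\|_\infty\lesssim\e^{-1/2}.
\end{equation}
Since $\p v$ is bounded in $L^\infty_tL^2_x$, $v$ is bounded in $C^{1/2}(\R^2)$. We pass to a subsequence such that $v\to u$ locally uniformly and \eqref{eq:mu} holds. Set
\[
P_\pm=\p_\pm v,\qquad \Q=D^2\pi(U)(\p_+U,\p_-U),\qquad \Theta=|P_+||\p_-U|+|\p_+U||P_-| .
\]

\begin{lemma}\label{lem:eqs}
There is a smooth family $\mathcal C(p)$ of vector-valued quadratic forms such that
\begin{gather}
\p_+\p_-v=\Q-\tfrac12\nabla M(v)|w|^2+O(\e^{1/2}|w|^2),\label{eq:v}\\
\e^2\p_+\p_-w+M(v)w=\e G,\qquad G=-\Q+\mathcal C(v)(w,w)+O(\e|w|^3).\label{eq:w}
\end{gather}
Moreover $|\Q|\lesssim\Theta$, and
\begin{equation}\label{eq:Q}
\Q=A(v)(P_+,P_-)+B(v)(P_+,\e\p_-w)+B(v)(P_-,\e\p_+w)+O(\e^{1/2}\Theta).
\end{equation}
\end{lemma}

\begin{proof}
We have $\p_+\p_-v=\Q-\e^{-2}D\pi(U)\nabla V(U)$ and
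\[
\nabla V(U)=\e M(v)w+\tfrac12\e^2D^3V(v)(w,w)+O(\e^3|w|^3).
\]
Now $D\pi(U)w=0$ and $D\pi(U)=\Pi_v+O(\e|w|)$. Differentiating \eqref{eq:V} along $N$ gives $\Pi_vD^3V(v)(w,w)=\nabla M(v)|w|^2$. This proves \eqref{eq:v} with remainder $O(\e|w|^3)$, and subtracting it from \eqref{eq:main} gives \eqref{eq:w}.

For \eqref{eq:Q}, split $\p_\pm U$ into the parts
\[
\Pi_v\p_\pm U=P_\pm+O(\e|w||P_\pm|),\qquad \Pi_v^\perp\p_\pm U=\Pi_v^\perp\e\p_\pm w .
\]
Since $\pi$ is constant on the normal fibres, $D^2\pi(U)$ vanishes on pairs of vectors normal to $N$ at $v$. In the other three terms we replace $D^2\pi(U)$ by $D^2\pi(v)$, at the cost of $O(\e|w|\Theta)$.
\end{proof}

\subsection{Uniform estimates}

\begin{lemma}[Null estimates]\label{lem:null}
We have $\|w\|_{Y_\pm}+\|\p_\mp U\|_{Y_\pm}+\|P_\pm\|_{X_\pm}+\|\Theta\|_2\lesssim1$.
\end{lemma}

\begin{proof}
The energy flux through a line with direction $e_\mp$ has density $\frac12|\p_\mp U|^2+\e^{-2}V(U)$. The energy identity on characteristic triangles thus gives the first two bounds. For a unit interval $J$, \eqref{eq:v} and these bounds give
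\[
\sup_{\beta\in J}|P_+(\alpha,\beta)|\lesssim\int_J\big(|P_+|+|\p_+U||\p_-U|+|w|^2\big)\dd\beta\lesssim1+\|\p_+U(\alpha,\cdot)\|_{L^2(J)} .
\]
Taking the $L^2$ norm in $\alpha$ bounds $P_+$ in $X_+$. The case of $P_-$ is symmetric, and the bound on $\Theta$ follows from \eqref{eq:XY}.
\end{proof}

\begin{lemma}[Dispersion]\label{lem:L4}
We have $\|w\|_4^2\lesssim\e^{-5/12}$. Hence $\|G\|_2+\|\p_+\p_-v\|_2\lesssim\e^{-5/12}$.
\end{lemma}

\begin{proof}
Let $I$ be a time interval of length $\ell=\e^{2/3}$, and let $(\varphi_j)$ be a partition of unity on $\T$ at scale $\ell$. On $I\times\supp\varphi_j$, the function $M(v)$ differs from a constant $M_j$ by $O(\ell^{1/2})=O(\e^{1/3})$. Also $\e/\ell=\e^{1/3}$. By \eqref{eq:w} and \eqref{eq:basic}, the function $r_j=(\e^2\p_+\p_-+M_j)(\varphi_jw)$ satisfies
\[
|r_j|\lesssim\mathbf 1_{\supp\varphi_j}\big(\e\Theta+\e^{1/3}|w|+\e^{1/3}|\e\p_xw|\big).
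\]
Therefore $\sum_j\e^{-2}\|r_j\|_{L^1L^2}^2\lesssim\e^{-2}\ell(\e^2+\e^{2/3}\ell)\lesssim1$. Theorem \ref{thm:Str} and the inclusion $\ell^2\subset\ell^6$ yield $\int_{I\times\T}|w|^6\lesssim\e^{-1}$. Summing over $O(1/\ell)$ intervals gives $\|w\|_6^6\lesssim\e^{-5/3}$, and so $\|w\|_4^4\leq\|w\|_2\|w\|_6^3\lesssim\e^{-5/6}$.
\end{proof}

For a smooth function $\Phi$ on $N$ we have
\begin{equation}\label{eq:FTC}
S_z\Phi(v)-\Phi(v)=\e\sum_\pm z^\pm\int_0^1S_{sz}\p_\pm\Phi(v)\dd s .
\end{equation}
Lemma \ref{lem:null} and \eqref{eq:XY} then give
\begin{equation}\label{eq:shift}
\|(S_z\Phi(v)-\Phi(v))S_{z'}w\|_2\lesssim\e|z| .
\end{equation}
In particular, $S_zw$ almost solves a Klein--Gordon equation in $z$ with mass frozen at $y$:
\begin{equation}\label{eq:frozen}
E_z:=\big(\p_{z^+}\p_{z^-}+M(v)\big)S_zw,\qquad \|E_z\|_2\lesssim\e^{7/12}(1+|z|).
\end{equation}
It follows from \eqref{eq:mu} that $\mu$ is supported on the mass shell $\{\sigma_+\sigma_-=M(u)\}=\{\tau=\pm h\}$.

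\subsection{Proof of Theorem \ref{thm:limit}(a)}

By \eqref{eq:mu}, $|w|^2\w\rho:=\int_\sigma\dd\mu$. Since $\p_+\p_-v$ is bounded in $L^\infty_tL^1_x$ and $v\to u$ locally uniformly,
\[
P_+^iP_-^j=\p_+\big[(v^i-u^i)P_-^j\big]-(v^i-u^i)\p_+P_-^j+\p_+u^iP_-^j\w\p_+u^i\,\p_-u^j .
\]
The same computation, with $\e w$ in place of $v-u$, gives $\e\p_\pm w^iP_\mp^j\w0$. Thus \eqref{eq:v} and \eqref{eq:Q} yield the wave equation in \eqref{eq:WM}. As $\p_t^2v$ is bounded in $L^\infty_tH^{-1}_x$, the functions $\p_\pm u(t)$ are weakly continuous and the data are attained. \qed

\medskip
By Lemma \ref{lem:null}, $u$ and $\rho$ also satisfy Definition \ref{def}(b).

\section{The cubic terms}

\subsection{Three compensated compactness lemmas}

The first lemma says that a product of two normal waves is negligible at frequencies near the mass shell.

\begin{lemma}\label{lem:www}
Let $\Omega$ be a bounded set on which $M(v)\geq M_0>0$, let $\chi\in C_c^\infty(\{0<\sigma_+\sigma_-<4M_0\})$ and let $\Phi\in C^\infty(N)$. Then
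\[
\big\|\chi(\e D)\big[\Phi(v)w^iw^j\big]\big\|_{L^1(\Omega)}\lesssim\e^{7/12}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:shift} we may take $\Phi=1$. Fix $y\in\Omega$ and write $M=M(v(y))$, $a=\p_{z^+}$ and $b=\p_{z^-}$. Consider the following bounded functions of $(z,s)\in\R^2\times\R$:
\[
W=S_{z+se_+}w^i(y),\qquad W'=S_{z-se_+}w^j(y),\qquad \Gamma=WW' .
\]
We have $(a^2-\p_s^2)\Gamma=4\,aW\,aW'$. Applying $b$ and using \eqref{eq:frozen}, we get
\[
\big(-b\,\p_s^2+a(ab+4M)\big)\Gamma=R:=4E^i_{z+se_+}\,aW'+4\,aW\,E^j_{z-se_+}.
\]
After a Fourier transform in $z$, the operator on the left becomes
\[
i\sigma_-(\lambda^2-\p_s^2),\qquad \lambda^2=\frac{\sigma_+}{\sigma_-}(4M-\sigma_+\sigma_-).
\]
Near $\supp\chi$, the function $\lambda$ is smooth, real and bounded away from zero, uniformly in $y$. The operator is thus invertible there on tempered distributions, and
\[
\chi(\e D)[w^iw^j](y)=\iint L(z,s)R(z,s)\dd z\dd s,\qquad\text{where }\int L(z,s)e^{i\sigma\cdot z}\dd z=\chi(\sigma)\frac{e^{-\lambda|s|}}{2i\sigma_-\lambda}.
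\]
The kernel $L$ decays faster than any power of $|z|+|s|$, uniformly in $y$. By \eqref{eq:frozen} and \eqref{eq:basic}, $\int_\Omega|R|\dd y\lesssim\e^{7/12}(1+|z|+|s|)$, and the lemma follows.
\end{proof}

Let $\G_\pm$ be the class of sequences $g=(g_\e)$ of real functions on $\R^2$, not necessarily periodic, with
\[
\|g\|_{X_\pm}\lesssim1,\qquad \|\p_\mp g\|_2\lesssim\e^{-5/12}.
\]
By Lemmas \ref{lem:null} and \ref{lem:L4}, this class contains $\p_\pm M(v)$ and the components of $P_\pm$. For $g\in\G_\pm$,
\begin{equation}\label{eq:G}
\|S_{se_\mp}g-g\|_2\lesssim\e^{7/12}|s|,\qquad \|S_zg\,S_{z'}w\|_2\lesssim1 .
\end{equation}
The second lemma says that a pair of normal waves does not see oscillations of $g$ at scale $\e$.

\begin{lemma}\label{lem:gww}
If $g\in\G_\pm$, then $(S_{z_1}g-g)\,S_{z_2}w^i\,S_{z_3}w^j\w0$ for all $z_1,z_2,z_3$.
\end{lemma}

\begin{proof}
Say $g\in\G_+$, and let $c_\e(z_1,z_2,z_3)=S_{z_1}g\,S_{z_2}w^iS_{z_3}w^j$. In the norm $\|\cdot\|_1$, this function is uniformly bounded and uniformly Lipschitz in $(z_2,z_3)$, by \eqref{eq:G} and \eqref{eq:basic}. It is also a translate of $c_\e(0,z_2-z_1,z_3-z_1)$. Hence any subsequence has a further subsequence converging, for all $(z_1,z_2,z_3)$, to a Lipschitz measure-valued function $c$.

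Write $a_k=\p_{z_k^+}$ and $b_k=\p_{z_k^-}$. In the sense of distributions,
\[
\textstyle\sum_ka_kc=\sum_kb_kc=0,\qquad b_1c=0,\qquad a_2b_2c=a_3b_3c=-M(u)c .
\]
The first relations express translation invariance. The next one follows from \eqref{eq:G}, since $\e^{7/12}\|w\|_4^2\to0$. The last ones follow from \eqref{eq:frozen} and \eqref{eq:G}. In particular $b_2c=-b_3c$, and therefore
\[
M(u)\,a_1c=-a_2b_2a_1c=a_2b_2(a_2+a_3)c=a_2(a_2b_2-a_3b_3)c=0 .
\]
As $M>0$, $c$ does not depend on $z_1$.
\end{proof}

The third lemma locates the resonance. A \emph{window} is a real even function $\psi\in C_c^\infty(\R\setminus\{0\})$. Its \emph{norm} is $\|k\|_{L^1}$, where $\psi(\zeta)=\int k(s)e^{is\zeta}\dd s$. We put $\Lambda_\pm=\int k(s)S_{se_\pm}\dd s$. This is the multiplier with symbol $\psi(\sigma_\pm)$, and it preserves $\G_\pm$.

\begin{lemma}\label{lem:ggw}
Let $g_+\in\G_+$ and $g_-\in\G_-$.
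\begin{enumerate}
\item If $\Lambda_+g_+\to0$ in $L^2_{\rm loc}$ for every window, then $g_+g_-S_zw\w0$ for every $z$.
\item For every window $\psi$ there is a window $\psi'$, with norm bounded by an absolute constant and with multipliers $\Lambda'_\pm$, such that $(\Lambda_+g_+)(g_--\Lambda'_-g_-)\,\e\p_+w\w0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:XY}, $\|g_+g_-\|_2\lesssim1$. As before, we may assume that $g_+g_-S_zw\w\gamma(z)$ for all $z$, where $\gamma$ is bounded and Lipschitz. By \eqref{eq:frozen}, $(\p_{z^+}\p_{z^-}+M(u))\gamma=0$. Dividing test symbols by $M(u(y))-\sigma_+\sigma_-$, we find that the Fourier transform of $\gamma$ in $z$ is supported in
\[
\Sigma=\{\min M\leq\sigma_+\sigma_-\leq\max M\}.
\]
By translation invariance and \eqref{eq:G}, replacing $g_\pm$ by $S_{se_\pm}g_\pm$ turns $\gamma(z)$ into $\gamma(z-se_\pm)$. Replacing $g_\pm$ by $\Lambda_\pm g_\pm$ therefore multiplies $\hat\gamma$ by $\psi(\sigma_\pm)$.

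In case (a) we conclude that $\hat\gamma$ is supported in $\Sigma\cap\{\sigma_+=0\}$, which is empty.

For (b), fix an even $\theta\in C_c^\infty(\R)$ equal to $1$ near $0$, and let $\psi'(\zeta)=\theta(\zeta/R)-\theta(R\zeta)$. For large $R$, the function $\psi(\sigma_+)(1-\psi'(\sigma_-))$ vanishes near $\Sigma$. So, with $\tilde g_-=g_--\Lambda_-'g_-$, we have $(\Lambda_+g)\,\tilde g_-w\w0$ for every $g\in\G_+$. Now move the derivative $\e\p_+$ off $w$ by integrating by parts. The term in which it falls on $\tilde g_-$ is $O(\e^{7/12})$, and the term in which it falls on the test function is $O(\e)$. The remaining term tends to zero because $\e\p_+\Lambda_+g_+=\Lambda_+g$, where $g\in\G_+$ is obtained from $g_+$ by a smooth compactly supported multiplier in $\sigma_+$.
\end{proof}

\subsection{Propagation of the non-resonance condition}

\begin{proposition}\label{prop:nonres}
Under Hypotheses \ref{hyp}, $\Lambda_\pm P_\pm\to0$ in $L^2_{\rm loc}(\R^2)$ for every window.
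\end{proposition}

\begin{proof}
By time reversal we need only consider $t\geq0$. Taking the supremum over windows of norm at most $1$, define
\[
\mathcal D_+(T)=\sup_\psi\limsup_{\e\to0}\sup_\beta\big\|\mathbf 1_{\{0\leq t\leq T\}}\Lambda_+P_+(\cdot,\beta)\big\|_{L^2(\dd\alpha)},
\]
and define $\mathcal D_-(T)$ symmetrically. These numbers are finite by Lemma \ref{lem:null}, and they vanish for $T=0$. Suppose that $\mathcal D_\pm(T_0)=0$, and let $T=T_0+\delta$ with $\delta\leq\frac12$. We claim that
\begin{equation}\label{eq:D}
\mathcal D_\pm(T)\leq C\delta^{1/2}\big(\mathcal D_+(T)+\mathcal D_-(T)\big),
\end{equation}
with $C$ independent of $T_0$ and $\delta$. Fixing $\delta$ small and iterating then proves the proposition. We treat $\mathcal D_+$.

\step{1} duality. Fix a window of norm at most $1$. We must bound
\[
I_\e=\int g\cdot\Lambda_+P_+(\alpha,\beta_\e)\dd\alpha=\int\tilde g\cdot P_+(\alpha,\beta_\e)\dd\alpha,\qquad \tilde g=\Lambda_+g .
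\]
Here $\beta_\e$ is arbitrary, and $g=g_\e(\alpha)$ is a unit vector of $L^2(\R;\R^n)$ supported in $[T_0-\beta_\e,T-\beta_\e]$. By periodicity we may assume that $\beta_\e\to\beta_*$. The components of $g$ and $\tilde g$ belong to $\G_+$.

Let $r>0$ be small. Choose a cutoff $\varphi_1(\alpha)$ equal to $1$ near $[T_0-\beta_*,T-\beta_*]$ and supported within distance $r$ of this interval. As the kernel of $\Lambda_+$ decays rapidly, inserting or removing the factor $\varphi_1$ next to $\tilde g$ costs $o(1)$. On the line $t=0$ we have $x=2\alpha$, so Hypothesis \ref{hyp}(c) gives
\[
\int\varphi_1\tilde g\cdot P_+(\alpha,-\alpha)\dd\alpha=\int g(\alpha)\cdot\big[\psi(2\e D_x)P_+|_{t=0}\big](2\alpha)\dd\alpha+o(1)=o(1).
\]
Hence $I_\e=\int\varphi_1\tilde g\cdot\int_{-\alpha}^{\beta_\e}\p_-P_+\dd\beta\dd\alpha+o(1)$.

Let $\varphi$ be the product of $\varphi_1$ with smooth cutoffs to $\{t>r\}$ and $\{\beta<\beta_*-2r\}$, each with a transition layer of width $r$. Then $\varphi\in C_c^\infty(\{0<t<T\})$. The last integral differs from $\iint\varphi\tilde g\cdot\p_-P_+$ by an integral over a bounded set $Z$, which lies within $O(r)$ of the lines $t=0$ and $\beta=\beta_*$. We have $|\p_-P_+|\lesssim\Theta+|w|^2$ and $\|\tilde g\|_{L^2(Z)}\lesssim r^{1/2}$. By \eqref{eq:basic} and Lemma \ref{lem:null}, the function $\alpha\mapsto\int\mathbf 1_Z|w|^2\dd\beta$ is bounded and has integral $O(r)$, so its $L^2$ norm is $O(r^{1/2})$. Thus
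\[
I_\e=\iint\varphi\,\tilde g\cdot\p_-P_+\dd\alpha\dd\beta+O(r^{1/2})+o(1).
\]
We insert \eqref{eq:v} and \eqref{eq:Q} here. Their remainders contribute $O(\e^{1/2})$.

\step{2} the terms which vanish. Since $\psi(0)=0$, we have $\tilde g=\int k(s)(S_{se_+}g-g)\dd s$. The term with $\nabla M(v)|w|^2$ therefore tends to zero by Lemma \ref{lem:gww}. Next, $\tilde g^iP_+^j\,\e\p_-w^l$ is bounded in $L^1_{\rm loc}$ and equals
\[
\e\p_-(\tilde g^iP_+^jw^l)-\e\,\tilde g^iw^l\p_-P_+^j ,
\]
which tends to zero in distributions. This removes the term with $B(v)(P_+,\e\p_-w)$.

\step{3} the resonant term. In the term with $B(v)(P_-,\e\p_+w)$, Lemma \ref{lem:ggw}(b) allows us to replace $P_-$ by $\Lambda_-'P_-$. Split $\supp\varphi$ into its parts $Z_0$ and $Z_1$, where $t\leq T_0$ and $t>T_0$ respectively. The contribution of $Z_j$ is at most
\[
C\|\tilde g\|_{L^2(\R)}\,\sup_\alpha\|\mathbf 1_{Z_j}\Lambda_-'P_-\|_{L^2(\dd\beta)}\,\|\e\p_+w\|_{L^2(Z_j)} .
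\]
For $j=0$ this tends to zero. The set $Z_1$ has diameter $O(1)$ and time extent at most $\delta$, so for $j=1$ the upper limit is at most $C\delta^{1/2}\mathcal D_-(T)$.

\step{4} the term with $A$. After a translation, this term is
\[
\int k(s)\iint g\cdot S_{-se_+}\big[\varphi A(v)(P_+,P_-)\big]\dd\alpha\dd\beta\dd s .
\]
The shift can be removed from $\varphi A(v)$ by uniform continuity. It can also be removed from $P_-$. Indeed, $|g||S_{-se_+}P_+|$ is locally bounded in $L^1_\alpha L^\infty_\beta$, while for fixed $s$ and a bounded interval $J$,
\[
\sup_\alpha\int_J|S_{-se_+}P_--P_-|\dd\beta\lesssim(\e|s|)^{1/2}\|\p_+P_-\|_2\to0 .
\]
We are left with $\iint\varphi\,g\cdot A(v)(\Lambda_+P_+,P_-)$. The contribution of $Z_0$ tends to zero because $\mathcal D_+(T_0)=0$. That of $Z_1$ is at most
\[
C\|g\|_{L^2(Z_1)}\,\|P_-\|_{X_-}\sup_\beta\|\mathbf 1_{Z_1}\Lambda_+P_+\|_{L^2(\dd\alpha)},
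\]
with upper limit at most $C\delta^{1/2}\mathcal D_+(T)$. Letting $r\to0$ gives \eqref{eq:D}.
\end{proof}

\section{The Vlasov equation}

We now assume all of Hypotheses \ref{hyp}. Let $\mu^-$ be the restriction of $\mu$ to the sheet $\{\tau=-h\}$.

\subsection{A transport equation with an unknown force}

We first define the value of a sequence in $\G_\pm$ as it is felt by the normal waves.

\begin{lemma}\label{lem:felt}
Let $g\in\G_\pm$. Along a subsequence, there is a real function $[g](y,\sigma)$, even in $\sigma$ and in $L^2(\mu)$ locally in $y$, such that
\[
g\,S_zw\cdot S_{z'}w\w\int_\sigma e^{i\sigma\cdot(z-z')}[g]\dd\mu\qquad\text{for all }z,z' .
\]
\end{lemma}

\begin{proof}
We may assume that $g\,S_zw\cdot w\w\kappa(z)$ for all $z$, where $\kappa$ is real, bounded and Lipschitz. By Lemma \ref{lem:gww} and translation invariance, $g\,S_zw\cdot S_{z'}w\w\kappa(z-z')$. In particular $\kappa$ is even. Take finitely many $\chi_j\in C_c^\infty(\R^2)$, with kernels $K_j$, and test functions $\varphi_j$ supported in a fixed bounded set. By \eqref{eq:G} and \eqref{eq:mu},
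\[
\Big|\sum_j\int K_j(z)\langle\kappa(z),\varphi_j\rangle\dd z\Big|=\lim_{\e\to0}\Big|\int gw\cdot\sum_j\varphi_j\chi_j(\e D)w\dd y\Big|\lesssim\Big\|\sum_j\varphi_j\chi_j\Big\|_{L^2(\mu)} .
\]
The Riesz representation theorem gives $[g]$ with $\kappa(z)=\int_\sigma e^{i\sigma\cdot z}[g]\dd\mu$. It is real and even, because $\kappa$ and $\mu$ are.
\end{proof}

We fix a subsequence along which $F_\pm:=[\p_\pm M(v)]$ exist. Further subsequences will only serve to prove identities between objects which are now fixed.

Every point lies in a bounded open rectangle $\Omega=I\times J$, in the coordinates $(\alpha,\beta)$, such that $M_0<M(u)<2M_0$ on $\overline\Omega$ for some constant $M_0$. Fix such a rectangle. We call $\chi$ \emph{admissible} if
\[
\chi\in C_c^\infty(\{\tau<0,\ 0<\sigma_+\sigma_-<4M_0\};\mathbb C).
\]
Every function in $C_c^\infty(\R_\xi)$ agrees with an admissible one near the part of $\{\tau=-h\}$ lying over $\Omega$. For admissible $\chi$ we set
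\[
\omega=\chi(\e D)w,\qquad j_\pm=j_\pm[\chi]=-\Im(\e\p_\pm\omega\cdot\bar\omega).
\]
By \eqref{eq:mu}, $j_\pm\w-\int_\sigma\sigma_\pm|\chi|^2\dd\mu=\int_\sigma(h\mp\xi)|\chi|^2\dd\mu^-$.

\begin{proposition}\label{prop:balance}
For admissible $\chi$ there is a sequence $r_\e$, with $\|r_\e\|_2\lesssim1$, such that
\begin{equation}\label{eq:balance}
\p_+j_-+\p_-j_+=-2\Im(r_\e\cdot\bar\omega)+o_{L^1(\Omega)}(1).
\end{equation}
If $\chi$ is real, the right-hand side converges on $\Omega$, in distributions, to $-\sum_\pm\int_\sigma F_\pm\,\p_{\sigma_\pm}(\chi^2)\dd\mu$.
\end{proposition}

\begin{proof}
Applying $\chi(\e D)$ to \eqref{eq:w}, we find
\[
\p_+j_-+\p_-j_+=-2\Im(\e\p_+\p_-\omega\cdot\bar\omega)=-2\Im\Big(\big(\chi(\e D)G+\e^{-1}[M(v),\chi(\e D)]w\big)\cdot\bar\omega\Big).
\]
By Lemma \ref{lem:www} and \eqref{eq:basic}, the term $\mathcal C(v)(w,w)$ in $G$ contributes $O(\e^{7/12}\e^{-1/2})$ in $L^1(\Omega)$. The remainder in $G$ contributes $O(\e\|w\|_4^4)=O(\e^{1/6})$. This proves \eqref{eq:balance} with
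\[
r_\e=-\chi(\e D)\Q+\e^{-1}[M(v),\chi(\e D)]w ,
\]
which is bounded by Lemma \ref{lem:null} and \eqref{eq:shift}.

Next, $\Q\cdot S_zw\w0$ for every $z$. For the term with $A$ in \eqref{eq:Q}, this follows from Proposition \ref{prop:nonres} and Lemma \ref{lem:ggw}(a). The terms with $B$ are tangent at $v$, while $S_zw$ is normal at $S_zv$, so their contribution is $O(|\e z|^{1/2}\Theta|S_zw|)$. Hence $\chi(\e D)\Q\cdot\bar\omega\w0$.

Finally, by \eqref{eq:FTC},
\[
\e^{-1}[M(v),\chi(\e D)]w=-\sum_\pm\int\!\!\int_0^1z^\pm K(z)\,S_{sz}\p_\pm M(v)\;S_zw\dd s\dd z .
\]
After multiplication by $\bar\omega$, Lemma \ref{lem:gww} allows us to drop $S_{sz}$. The kernel $z^\pm K$ has symbol $-i\p_{\sigma_\pm}\chi$. By Lemma \ref{lem:felt}, the product thus converges to $i\sum_\pm\int_\sigma F_\pm\bar\chi\,\p_{\sigma_\pm}\chi\dd\mu$.
\end{proof}

\subsection{Identification of the force}

We disintegrate $\mu=2\mu_\alpha(\dd\beta,\dd\sigma)\dd\alpha$, so that $\rho_\alpha=\int_\sigma\dd\mu_\alpha$. Given admissible $\chi_1,\chi_2$, we write $\omega_l=\chi_l(\e D)w$. By Lemma \ref{lem:null}, all integrals over $J$ of products of two such functions are bounded uniformly in $\alpha$ and $\e$. This justifies the uses of dominated convergence in $\alpha$ below.

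\begin{lemma}[Convergence on null lines]\label{lem:slice}
Along a subsequence, for almost every $\alpha\in I$,
\[
(\omega_1\cdot\bar\omega_2)(\alpha,\cdot)\dd\beta\w\int_\sigma\chi_1\bar\chi_2\dd\mu_\alpha\quad\text{as measures on }J .
\]
\end{lemma}

\begin{proof}
By polarization we may take $\chi_1=\chi_2=\chi$. Let $\tilde\chi=|\sigma_-|^{-1/2}\chi$ and $\varphi\in C_c^\infty(J)$. By \eqref{eq:balance}, the function $\alpha\mapsto\int\varphi\,j_-[\tilde\chi]\dd\beta$ is bounded in $W^{1,1}(I)$.

We have $j_-[\tilde\chi]=\Re\big(b_1(\e D_\beta)\omega\cdot\overline{b_2(\e D_\beta)\omega}\big)$, where $b_1,b_2\in C_c^\infty(\R)$ are real and equal $|\sigma_-|^{1/2}$ and $|\sigma_-|^{-1/2}$ on $\supp\chi$. Moving $b_2(\e D_\beta)$ across $\varphi$ costs $O(\e)$, uniformly in $\alpha$. Hence
\[
\int\varphi|\omega|^2\dd\beta=\int\varphi\,j_-[\tilde\chi]\dd\beta+O(\e),
\]
and the left-hand side is precompact in $L^1(I)$. Its limit is given by \eqref{eq:mu}. We conclude by a diagonal argument over countably many $\varphi$.
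\end{proof}

\begin{lemma}[Point masses have a single momentum]\label{lem:mono}
For almost every $\alpha\in I$, the set $\{\beta=\beta',\ \sigma\neq\sigma'\}$ is null for $\mu^-_\alpha\otimes\mu^-_\alpha$ over $J\times J$.
\end{lemma}

\begin{proof}
Take real admissible $\chi_1,\chi_2$ and $\varphi\in C_c^\infty(\Omega)$, and put $j^l_\pm=\varphi\,j_\pm[\chi_l]$. By \eqref{eq:balance}, $\p_\alpha j^l_-+\p_\beta j^l_+$ is bounded in $L^1$. Let $\theta$ be smooth, with $\theta'$ compactly supported and $\theta'(0)=1$. The function
\[
\alpha\mapsto\iint\delta\,\theta\Big(\frac{\beta-\beta'}\delta\Big)j^1_-(\alpha,\beta)\,j^2_-(\alpha,\beta')\dd\beta\dd\beta'
\]
has compact support, so its derivative has integral zero. This gives, uniformly in $\e$,
\[
\iiint\theta'\Big(\frac{\beta-\beta'}\delta\Big)\big[j^1_+(\alpha,\beta)j^2_-(\alpha,\beta')-j^1_-(\alpha,\beta)j^2_+(\alpha,\beta')\big]\dd\beta\dd\beta'\dd\alpha=O(\delta).
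\]
Lemma \ref{lem:slice} applies to each $j_\pm[\chi_l]$. Letting $\e\to0$ and then $\delta\to0$, we obtain
\[
\int\dd\alpha\iint_{\beta=\beta'}\varphi^2\chi_1(\sigma)^2\chi_2(\sigma')^2(\sigma_+\sigma_-'-\sigma_-\sigma_+')\dd\mu_\alpha\dd\mu_\alpha=0 .
\]
Since $\varphi,\chi_1,\chi_2$ are arbitrary, $\sigma_+\sigma_-'=\sigma_-\sigma_+'$ almost everywhere on $\{\beta=\beta'\}$. There $\sigma$ and $\sigma'$ lie on the same branch of the same hyperbola, so $\sigma=\sigma'$.
\end{proof}

Let $H$ be the Heaviside function, with $H(0)=\frac12$.

\begin{lemma}\label{lem:half}
Let $\chi_1,\chi_2$ be real and admissible, and let $\varphi_1,\varphi_2\in C_c(\Omega)$. Put $n_l=\varphi_l|\omega_l|^2$ and $n_{l,\alpha}=\varphi_l\int_\sigma\chi_l^2\dd\mu_\alpha$. Then
\[
\iiint_{\beta'<\beta}n_1(\alpha,\beta)n_2(\alpha,\beta')\dd\beta\dd\beta'\dd\alpha\to\int\dd\alpha\iint H(\beta-\beta')\dd n_{1,\alpha}(\beta)\dd n_{2,\alpha}(\beta').
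\]
\end{lemma}

\begin{proof}
Let $H_\delta$ be continuous, affine on $[-\delta,\delta]$ and equal to $H$ elsewhere. With the kernel $H_\delta$ on both sides, the convergence follows from Lemma \ref{lem:slice}. Moreover $H_\delta\to H$ everywhere. It remains to bound the contribution of $H-H_\delta$ to the left-hand side.

This kernel is odd, bounded and supported in $[-\delta,\delta]$. So it only sees $n_1(\beta)n_2(\beta')-n_2(\beta)n_1(\beta')$ for $|\beta-\beta'|\leq\delta$. Up to an error which tends to zero with $\delta$, uniformly in $\e$, we may evaluate $\varphi_1$ and $\varphi_2$ at the same point. What is left is the difference of the squared lengths of the tensors $\omega_1(\beta)\otimes\omega_2(\beta')$ and $\omega_2(\beta)\otimes\omega_1(\beta')$. By the Cauchy--Schwarz inequality, the square of its contribution is at most a constant times
\[
\iiint\vartheta_\delta\,\big|\omega_1(\beta)\otimes\omega_2(\beta')-\omega_2(\beta)\otimes\omega_1(\beta')\big|^2\dd\beta\dd\beta'\dd\alpha ,
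\]
where $\vartheta_\delta\in C_c(I\times J\times J;[0,1])$ is a cutoff supported in $\{|\beta-\beta'|\leq2\delta\}$. Expanding the square and using Lemma \ref{lem:slice}, we see that this converges to
\[
\int\dd\alpha\iint\vartheta_\delta\,\big(\chi_1(\sigma)\chi_2(\sigma')-\chi_2(\sigma)\chi_1(\sigma')\big)^2\dd\mu_\alpha\dd\mu_\alpha .
\]
By Lemma \ref{lem:mono}, the last quantity tends to zero with $\delta$.
\end{proof}

\begin{proposition}\label{prop:force}
We have $F_\pm=\nabla M(u)\cdot(\p_\pm u)^*$ almost everywhere with respect to $\mu^-$.
\end{proposition}

\begin{proof}
By symmetry we treat $F_+$. Let $g=\p_+M(v)$, let $\chi_1$ be real and admissible, and let $\varphi_1\in C_c(\Omega)$. In the notation of Lemma \ref{lem:half}, it suffices to show that
\begin{equation}\label{eq:goal}
\iint g\,n_1\dd\alpha\dd\beta\to\int\dd\alpha\int\nabla M(u)\cdot(\p_+u)^*\dd n_{1,\alpha}.
\end{equation}
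Choose an open rectangle $\Omega'$ with $\supp\varphi_1\subset\Omega'\Subset\Omega$, and $\varphi_2\in C_c(\Omega)$ equal to $\frac12|\nabla M(u)|^2$ on $\Omega'$. Split
\[
g=g_{\rm reg}+g_{\rm sing},\qquad g_{\rm sing}(\alpha,\beta)=-\int_{-\infty}^\beta\varphi_2|w|^2(\alpha,\beta')\dd\beta' .
\]

\step{1} the regular part. By \eqref{eq:v}, $|\p_-g_{\rm reg}|\lesssim\Theta+o(1)|w|^2$ on $\Omega'$. Hence, on $\Omega'$,
\[
|g_{\rm reg}(\alpha,\beta)-g_{\rm reg}(\alpha,\beta')|\lesssim\|\Theta(\alpha,\cdot)\|_{L^2(J)}|\beta-\beta'|^{1/2}+o(1).
\]
Also, the weak $L^2$ limit $g_\infty$ of $g_{\rm reg}$ has $\p_\beta g_\infty\in L^2(\Omega')$, and we take its representative which is continuous in $\beta$. Mollifying $n_1$ in $\beta$ at scale $r$ changes $\iint g_{\rm reg}n_1$ by $O(r^{1/2})+o(1)$. By Lemma \ref{lem:slice}, the mollified sequence converges strongly in $L^2$. Letting $\e\to0$ and then $r\to0$, we get
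\[
\iint g_{\rm reg}\,n_1\dd\alpha\dd\beta\to\int\dd\alpha\int g_\infty\dd n_{1,\alpha}.
\]

\step{2} the singular part. By Fubini's theorem,
\[
\iint g_{\rm sing}\,n_1\dd\alpha\dd\beta=-\iint\varphi_2\,q\,|w|^2\dd\alpha\dd\beta',\qquad q(\alpha,\beta')=\int_{\beta'}^\infty n_1(\alpha,\beta)\dd\beta .
\]
The sequence $q$ is bounded and $\|\p_-q\|_2\lesssim\|w\|_4^2$, so $q\in\G_+$. Lemma \ref{lem:half}, with arbitrary $\chi_2$ and an arbitrary function in place of $\varphi_2$, identifies the function given by Lemma \ref{lem:felt}:
\[
[q](\alpha,\beta',\sigma)=\int H(\beta-\beta')\dd n_{1,\alpha}(\beta).
\]
This holds $\mu^-$-almost everywhere over $\Omega$, and hence $\mu$-almost everywhere by evenness. Lemma \ref{lem:felt} with $z=z'=0$ now gives
\[
\iint g_{\rm sing}\,n_1\dd\alpha\dd\beta\to-\int\dd\alpha\iint H(\beta-\beta')\varphi_2(\alpha,\beta')\dd\rho_\alpha(\beta')\dd n_{1,\alpha}(\beta).
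\]

\step{3} conclusion. Taking weak limits in $g=g_{\rm reg}+g_{\rm sing}$ shows that, almost everywhere in $\Omega'$,
\[
\nabla M(u)\cdot\p_+u=g_\infty-\int H(\beta-\beta')\varphi_2\dd\rho_\alpha(\beta').
\]
Since $H(0)=\frac12$, the right-hand side equals the mean of its one-sided limits at every $\beta$. For almost every $\alpha$ it therefore equals $\nabla M(u)\cdot(\p_+u)^*$ at every $\beta$. Steps 1 and 2 now give \eqref{eq:goal}.
\end{proof}

\subsection{Conclusion of the proof}

It remains to relate $\mu$ to the action measures, which are defined at fixed times.

\begin{lemma}\label{lem:time}
Fix $t$ and $\chi\in C_c^\infty(\{\tau<0\})$, and set $\chi^\flat(x,\xi)=\chi(-h(t,x,\xi),\xi)$. Then
\[
\big(\chi(\e D)w\big)(t)=\tfrac12\Op(\chi^\flat)w(t)+\tfrac i2\Op(\chi^\flat/h)\,\e\p_tw(t)+o_{L^2(\T)}(1).
\]
\end{lemma}

\begin{proof}
Take $\theta_0,\theta_1\in C_c^\infty(\R_\xi)$ with $\theta_0\chi=\chi$ and $\theta_1\theta_0=\theta_0$, and let $W(s)=\Op(\theta_0)w(t+\e s)$. As $G$ is bounded in $L^\infty_tL^1_x$, Bernstein's inequality shows that $\e\Op(\theta_0)G$ is $O(\e^{1/2})$ in $L^\infty_tL^2_x$. Hence \eqref{eq:w} gives
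\[
W''+\Op(\theta_1h^2)W=o_{L^2}(1),
\]
locally uniformly in $s$. The function
\[
\tfrac12\sum_\pm\Big(\Op(\theta_0e^{\mp ish})w(t)\pm i\Op(\theta_0e^{\mp ish}/h)\,\e\p_tw(t)\Big)
\]
satisfies the same approximate equation, with the same data at $s=0$. By Gr\"onwall's inequality it equals $W(s)+o_{L^2}(1)$. Finally, $(\chi(\e D)w)(t)=\int k(s,\e D_x)W(s)\dd s$, where $\int k(s,\xi)e^{i\tau s}\dd s=\chi(\tau,\xi)$. The lemma follows, since $\chi(h,\xi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}(b)]
Define the measure $f=2h\mu^-$ in the variables $(t,x,\xi)$. As $\mu$ is even, $\rho=\int_\xi h^{-1}\dd f$.

Let $\theta\in C_c^\infty(\R_\xi)$ be real, and let $\chi$ be real, admissible and equal to $\theta$ near the sheet $\{\tau=-h\}$ over $\Omega$. There we have $\p_{\sigma_\pm}(\chi^2)=\pm\frac12(\theta^2)'$. Since
\[
\p_+j_-+\p_-j_+=\p_t(j_-+j_+)+\p_x(j_--j_+),
\]
Propositions \ref{prop:balance} and \ref{prop:force} give
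\[
\p_t\int_\xi\theta^2\dd f+\p_x\int_\xi\frac\xi h\,\theta^2\dd f=-\int_\xi\frac F{2h}(\theta^2)'\dd f\quad\text{on }\Omega .
\]
The functions $\theta^2$ span $C_c^\infty(\R)$, so $f$ solves \eqref{eq:Vlasov}.

Now take a test function $\varphi(x)$ and a compact interval $I'$ with $I'\times\supp\varphi\subset\Omega$. Put $N_\e(t)=\int\varphi\,(j_-+j_+)(t,x)\dd x$. Since $\omega$ is bounded in $L^\infty_tL^2_x$, \eqref{eq:balance} implies
\[
|N_\e(t)-N_\e(t')|\lesssim|t-t'|^{1/2}+o(1)\quad\text{uniformly on }I' .
\]
So $N_\e$ converges uniformly to a continuous function $N_0$, and $N_0(t)\dd t=\int_{x,\xi}\varphi\theta^2\dd f$.

On the other hand, fix $t$, and let $f_t$ be the action measure along any further subsequence for which it exists. We have $j_-+j_+=-2\Im(\e\p_t\omega\cdot\bar\omega)$. Lemma \ref{lem:time}, applied to $\chi$ and to $i\tau\chi$, shows that $N_0(t)=\int\varphi\theta^2\dd f_t$. By a partition of unity, $f_t$ does not depend on the further subsequence. It therefore exists along the fixed subsequence for every $t$, and $f=f_t\dd t$. It is weakly continuous, because the functions $N_0$ are continuous and $\int h\dd f_t\lesssim1$. The other conditions of Definition \ref{def} were checked in Section \ref{sec:apriori}.
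\end{proof}

\section{The wave map--Vlasov system}

In this section we prove Theorem \ref{thm:unique} by comparing characteristics. Related results are the weak--strong stability theorem of Hauray \cite{Hauray} for the Vlasov--Poisson system, and the global existence theorem of Calogero--Rein \cite{CR} for the Nordstr\"om--Vlasov system, both in one dimension. Constants may now depend on $T$ and on the solutions.

\subsection{A representation formula}

Let $(u,f)$ be a weak solution on $[0,T]$ with data as in Theorem \ref{thm:unique}. On almost every line $\{\alpha=\text{const}\}$, equation \eqref{eq:line} holds, and by weak continuity the limit of $\p_+u$ at $t=0$ is the initial datum. By Definition \ref{def}(b), the mass of $\rho_\alpha$ and the integral of $|\p_-u|$ on these lines are uniformly bounded. Gr\"onwall's inequality gives $\p_+u\in L^\infty$, and likewise $\p_-u\in L^\infty$.

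Thus $F$ is bounded, and Theorem \ref{thm:super} represents $f$ by a measure $\eta$ on curves $(X,\Xi)$ with
\begin{equation}\label{eq:char}
\dot X=\Xi/h,\qquad \dot\Xi=-F/(2h).
\end{equation}
We lift $\eta$ periodically to curves with $X\in\R$. As $f_0$ has compact support, $|\Xi|\lesssim1$ and $|\dot X|\leq c<1$. Hence $\alpha$ and $\beta$ are bi-Lipschitz parameters on each curve, and $\dd t/h=2\dd\alpha/(h+\Xi)$. So $\rho_\alpha$ is the image of $(h+\Xi)^{-1}\eta$ under the map sending a curve to its intersection with the line. Integrating \eqref{eq:line}, we get, on almost every line $\{\alpha=\text{const}\}$ and at all its points with $0<t<T$,
\begin{equation}\label{eq:rep}
\begin{split}
(\p_+u)^*(t,x)={}&\p_+u(0,x+t)+\int_0^tA(u)\big((\p_+u)^*,(\p_-u)^*\big)(s,x+t-s)\dd s\\
&-\frac12\int\mathbf 1_{\{X(0)<x+t\}}H(X(t)-x)\,\frac{\nabla M(u)}{h+\Xi}\Big|_{s=s_X}\dd\eta .
\end{split}
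\end{equation}
Here $s_X$ is the solution of $s+X(s)=t+x$. The quotient is evaluated along the curve, and it is uniformly Lipschitz in $s$. The contributing curves have bounded total mass. There is a symmetric formula for $(\p_-u)^*$.

Call a point \emph{good} if both formulas hold on the null lines through it. For every $t$, almost every $x$ is good, and every curve is at a good point for almost every time. For $\delta>0$ let
\[
\lambda_\delta(t)=\sup\big\{f_s(I\times\R)/|I|:\ s\leq t,\ I\text{ an interval},\ |I|\geq\delta\big\}<\infty .
\]

\begin{lemma}\label{lem:mod}
At good points, with a constant independent of $\delta$,
\[
|(\p_\pm u)^*(t,x)-(\p_\pm u)^*(t,x')|\lesssim(1+\lambda_\delta(t))(|x-x'|+\delta).
\]
\end{lemma}

\begin{proof}
Let $d\geq\delta$. Let $Z(t)$ be the supremum of the left-hand side over both signs, all times up to $t$, and good points with $|x-x'|\leq d$. Subtract the formulas \eqref{eq:rep} at two such points $x<x'$. The weights in the last integral differ only if $X(0)\in[x+t,x'+t]$ or $X(t)\in[x,x']$. These curves have mass at most $2d\lambda_\delta(t)$. For the other curves, $s_X$ changes by $O(d)$. Hence $Z(t)\lesssim d(1+\lambda_\delta(t))+\int_0^tZ$, and we conclude by Gr\"onwall's inequality.
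\end{proof}

If $\rho$ is bounded up to some time, we may let $\delta\to0$. Then $\p_\pm u$ is Lipschitz in $x$, so the vector field in \eqref{eq:char} is Lipschitz and divergence-free. In this case $f_t$ is the image of $f_0$ under a measure preserving flow.

\subsection{Proof of Theorem \ref{thm:unique}}

\begin{proof}[Proof of (a)]
Let $(\bar u,\bar f)$ have bounded $\bar\rho$, and let $(u,f)$ be any weak solution with the same data. To each curve $(X,\Xi)$ of $\eta$ associate the characteristic $(\bar X,\bar\Xi)$ of $\bar u$ with the same initial point. Then $\bar f_t$ is the image of $\eta$ under $(\bar X,\bar\Xi)(t)$. Put
\[
D(t)=\operatorname*{ess\,sup}_\eta\,\sup_{s\leq t}\big(|X-\bar X|+|\Xi-\bar\Xi|\big)(s),\qquad Y(t)=\sum_\pm\|\p_\pm(u-\bar u)\|_{L^\infty([0,t]\times\T)} .
\]
Up to time $t$ we have $|u-\bar u|\lesssim Y(t)$, and $|F-\bar F|\lesssim Y(t)$ almost everywhere along the curves. As $\bar F$ is Lipschitz in $x$, \eqref{eq:char} gives $D(t)\lesssim\int_0^t(D+Y)$.

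Next subtract the formulas \eqref{eq:rep} for $u$ and $\bar u$. The weights differ only if $|\bar X(t)-x|\leq D(t)$. Since $\bar\rho$ is bounded, these curves have mass $O(D(t))$. For the other curves $|s_X-s_{\bar X}|\lesssim D(t)$, so the integrands differ by $O(D(t)+\int_0^tY)$. Hence $Y(t)\lesssim D(t)+\int_0^tY$. Gr\"onwall's inequality now gives $D=Y=0$.
\end{proof}

\begin{proof}[Proof of (b)]
Suppose that $\|f_s\|_{L^\infty}\leq\|f_0\|_{L^\infty}$ for $s\leq t_0$, as is true for $t_0=0$. Let $t\geq t_0$. By Lemma \ref{lem:mod} and Gr\"onwall's inequality, two curves which lie in a square of side $\delta$ at time $t$ were within distance
\[
C\delta\exp\Big(C\int_{t_0}^t(1+\lambda_\delta)\Big)
\]
of each other at time $t_0$. The $f_t$-measure of the square is thus at most $C\|f_0\|_{L^\infty}$ times the square of this distance. As the momenta are bounded, summing over squares gives
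\[
\lambda_\delta(t)\leq C\exp\Big(C\int_{t_0}^t(1+\lambda_\delta)\Big),
\]
with $C$ independent of $\delta$ and $t_0$. So $\lambda_\delta$ is bounded uniformly in $\delta$ up to time $t_0+c$, where $c>0$ does not depend on $t_0$. Then $\rho$ is bounded up to that time, the flow preserves measure, and the bound on $\|f_s\|_{L^\infty}$ extends to $s\leq t_0+c$. Finitely many such steps cover $[0,T]$.
\end{proof}

\appendix
\section{On the non-resonance hypothesis}\label{app}

\begin{proposition}
Theorem \ref{thm:limit}(b) is false without Hypothesis \ref{hyp}(c), even for $N=S^1\subset\R^2$ and $V=\frac12(|U|-1)^2$ near $N$.
\end{proposition}

\begin{proof}
For $\e=(4\pi j)^{-1}$, $j\in\mathbb N$, take $U(0)=(1,0)$ and $\p_tU(0)=(0,\cos(x/2\e))$. Hypotheses \ref{hyp}(a,b) hold with $f_0=0$. If Theorem \ref{thm:limit}(b) held along a subsequence, conservation of action would give $\rho=0$, that is, $w\to0$ in $L^2_{\rm loc}$.

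Write $U=re^{i\theta}$ and identify $w$ with $(r-1)/\e$. The equations become
\[
\e\p_+\p_-w+\e^{-1}w=r\,\p_+\theta\,\p_-\theta,\qquad \p_\mp(r\p_\pm\theta)=-\p_\pm r\,\p_\mp\theta .
\]
Integrate the second pair of equations along null lines. For $0\leq t\leq1$, Lemma \ref{lem:null} and the energy bound give
\[
\|r\p_+\theta(t)-\cos(\alpha/\e)\|_{L^2(\T)}+\|r\p_-\theta(t)-\cos(\beta/\e)\|_{L^2(\T)}\lesssim t^{1/2}.
\]
Let $\varphi\in C_c^\infty(0,1)$ have integral $1$, and test the first equation with $\varphi(t/T)\cos(t/\e)$, where $0<T\leq1$. After integrating by parts, the terms of order $\e^{-1}$ on the left cancel, so the left-hand side tends to zero. Since
\[
\cos(\alpha/\e)\cos(\beta/\e)=\tfrac12\cos(t/\e)+\tfrac12\cos(x/\e),
\]
the right-hand side is $T/4+O(T^{3/2})+o(1)$. For small $T$ this is a contradiction.
\end{proof}

\end{document}
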